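\documentclass[twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathcal A}
\newcommand{\cc}{\mathcal C}
\newcommand{\W}{\mathcal W}
\newcommand{\hW}{\widehat{\mathcal W}}
\newcommand{\LL}{\mathbf L}
\newcommand{\tC}{\widetilde C}
\newcommand{\tH}{\widetilde H}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sh}{Sh}
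\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Curve graph boundaries are not N\"obeling spaces]
{Curve graph boundaries in genus at least four are not N\"obeling spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Gromov boundary of the curve graph of a surface is its space of ending
laminations. We show that for an orientable surface of genus $g\geq 3$ with $b$
boundary components this space has covering dimension exactly $4g+b-7$. For
$g\geq 4$ it follows that the boundary is not a N\"obeling space, which
disproves a conjecture of Hensel and Przytycki and answers a question of
Bestvina and Bromberg. In addition, we prove that every admissible multiarc and
curve graph on such a surface has asymptotic dimension at least $4g+b-6$.
\end{abstract}

\maketitle

\section{Introduction and main results}

Fix an orientable surface $\Sigma=\Sigma_g^b$, compact and connected, of genus
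$g$ and with $b$ boundary components, and put $\xi=3g+b-3$. By work of Vokes
\cite{vokes} and Kopreski \cite{kop}, the large-scale geometry of any natural
graph of arcs and curves on $\Sigma$ is assembled from the curve graphs of its
witnesses. We study the boundaries of these building blocks. The curve graph
$\cc\Sigma$ is hyperbolic \cite{MM}, and $\partial\cc\Sigma$ is the space of
ending laminations \cite{kla}. The following spaces have been the expected
models for it.

\begin{definition}
For $q\leq p$, let $\R^p_q$ be the set of points of $\R^p$ with at most $q$
rational coordinates. The \textit{N\"obeling space} of dimension $q$ is
$\R^{2q+1}_q$.
\end{definition}

Our main results are as follows.

\begin{theorem}\label{thm:dim}
If $g\geq3$, then $\dim\partial\cc\Sigma=4g+b-7$. Moreover,
$\check H^{4g+b-7}(\partial\cc\Sigma;\Z/2)\neq0$.
\end{theorem}

\begin{theorem}\label{thm:nob}
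If $g\geq4$, then $\partial\cc\Sigma$ is not homeomorphic to a N\"obeling
space, nor to any $\R^p_q$.
\end{theorem}

As in \cite{kop}, a graph whose vertices are non-empty arc and curve systems is
\textit{admissible} if it is connected, $\PMod(\Sigma)$ acts on it naturally,
and adjacent vertices have uniformly bounded intersection number.

\begin{theorem}\label{thm:asdim}
If $g\geq3$, then $\asdim\A\geq4g+b-6$ for every admissible multiarc and curve
graph $\A$ on $\Sigma$.
\end{theorem}

Most of the work goes into the lower bound in Theorem~\ref{thm:dim}. In
Section~\ref{sec:comp} we replace the curve complex of a closed surface by the
poset of compression bodies and cone off the fixed set of each reflection. In
the resulting complex, every non-trivial pure reducible group has acyclic fixed
set. In Section~\ref{sec:chains} we deduce that an explicit cycle in this
complex bounds no infinite chain that avoids $\partial\cc\Sigma$. In
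Section{sec:dim} duality converts that cycle into a cohomology class of the
boundary, and we prove the matching upper bound.

We owe the passage between group cohomology and boundaries to Bestvina and Mess
\cite{BM}, and the generators of the Steinberg module to Broaddus \cite{broad}.
The exceptional role of $I$-bundles below parallels their role in Masur and
Schleimer's work on the disk complex \cite{MS}.

\subsection{Background}

Hensel and Przytycki \cite{HP} identified $\partial\cc\Sigma$ with the
N\"obeling curve when $\xi=2$, and proposed the following. Bestvina and Bromberg
had independently asked the same question (see the introduction of
\cite{gabai}).

\begin{conjecture}[Hensel--Przytycki]\label{conj}
Every ending lamination space is homeomorphic to a N\"obeling space.
\end{conjecture}

Gabai \cite{gabai} proved Conjecture~\ref{conj} in genus $0$, and showed in
every genus that $\partial\cc\Sigma$ is finite-dimensional, $(\xi-2)$-connected
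and locally $(\xi-2)$-connected. For higher genus he suggested the spaces
$\R^p_q$ \cite[\S19]{gabai}. Hamenst\"adt \cite{ham} obtained the bound
$\dim\partial\cc\Sigma\leq\vcd\Mod(\Sigma)-1$ and expected it to be sharp. The
value in Theorem~\ref{thm:dim} is $\vcd-2$ if $b=0$ and $\vcd-3$ otherwise, and
it exceeds $\xi-1$ by $g-3$. Bestvina and Bromberg \cite{BB} showed that
$\asdim\cc\Sigma\leq4g+b-3$, so Theorem~\ref{thm:asdim} determines
$\asdim\cc\Sigma$ to within $3$. We do not determine its exact value, nor the
homeomorphism type of $\partial\cc\Sigma$.

\subsubsection{Conventions}
From now on $g\geq3$, and boundary components are regarded as punctures. Let
\[
S=\Sigma_g^0,\qquad \F=\Z/2,\qquad m=2g-2,\qquad \epsilon=\min(b,1),\qquad
t=m+1+\epsilon .
\]
We write $\cc\Sigma$ both for the curve graph and for the curve complex.
Curves are \textit{disjoint} if their intersection number is zero; they may be
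equal.

Let $\Gamma_0\leq\Mod(S)$ be the kernel of the action on $H_1(S;\Z/3)$. For
$c\leq b$ let $\Gamma_c$ be its preimage in $\PMod(\Sigma_g^c)$, and let
$\Gamma=\Gamma_b$. These groups are of type F, that is, they have finite
classifying spaces. An element of $\Gamma_0$ that preserves a multicurve fixes
each component and each of its sides \cite{ivanov}, and the same follows for
$\Gamma_c$. A subgroup is \textit{reducible} if it fixes a curve. This includes
the trivial subgroup.

For a complex $P$ of $G$-modules, $H_*(G;P)$ denotes hyperhomology. We use
Smith theory in the following form \cite[Ch.~III]{bredon}: for a finite
$2$-group, an equivariant $\F$-homology equivalence of finite-dimensional
complexes restricts to an $\F$-homology equivalence of fixed sets.

\subsubsection{Duality}
A duality group $G$ of dimension $d$ has a module $D_G$ such that
$H^j(G;V)\cong H_{d-j}(G;D_G\otimes V)$ for all $V$. In an extension of duality
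groups, dimensions add and dualizing modules are tensored \cite{BE}. By Harer
\cite{harer}, $\Gamma_0$ is a duality group of dimension $4g-5$, and its
dualizing module $\St$ is the reduced homology of $\cc S$, which is
concentrated in degree $m$.

Let $\Pi_c\cong\pi_1\Sigma_g^{c-1}$ be the kernel of $\Gamma_c\to\Gamma_{c-1}$.
Then $\Pi_1$ has dimension $2$ and dualizing module $D_1=\Z$. For $c\geq2$,
$\Pi_c$ has dimension $1$ and dualizing module $D_c=\ker(\Z[A_c]\to\Z)$. Here
$A_c$ is the set of cusps of the universal cover of $\Sigma_g^{c-1}$, or
equivalently the set of curves in $\Sigma_g^c$ that bound a disk containing the
last puncture and exactly one other. Thus $B=\ker(\Gamma\to\Gamma_0)$ has
dimension $b+\epsilon$ and dualizing module $D=D_1\otimes\dots\otimes D_b$, and
\begin{equation}\label{eq:dual}
H^{4g+b-5+\epsilon-i}(\Gamma;V)\cong H_i(\Gamma;\St\otimes D\otimes V).
\end{equation}
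Again by \cite{harer}, $\St\otimes D$ is the reduced homology of $\cc\Sigma$,
which is concentrated in degree $m+b-\epsilon$.

\begin{lemma}\label{lem:tree}
Let $K\leq\Gamma_{c-1}$ be reducible. Its preimage $K'\leq\Gamma_c$ acts on a
tree $T$ without inversions and with finite quotient. If $c\geq2$, there is an
equivariant map from $A_c$ to the vertices of $T$. The stabilizers in $K'$ of
vertices, edges, and elements of $A_c$ are reducible, and each maps onto a
finite-index subgroup of $K$ with finitely generated free kernel.
\end{lemma}

\begin{proof}
Let $T$ be the tree dual to the lifts, to the universal cover, of a curve
$\alpha$ fixed by $K$. Placing the new puncture in the region corresponding to
a vertex turns $\alpha$ into a curve of $\Sigma_g^c$, equivariantly (see
\cite{KLS}). Send each cusp to the region containing it. The last assertion
holds because $\Pi_c$ has finitely many orbits of vertices, edges and cusps,
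with finitely generated free stabilizers.
\end{proof}

\section{Compression bodies and reflections}\label{sec:comp}

For a non-empty multicurve $\tau\subset S$, let $W(\tau)$ be the compression
body with outer boundary $S$ obtained by attaching $2$-handles to $S\times I$
along $\tau$ and capping off spheres. A compression body $W$ is determined rel
$S$ by $\ker(\pi_1S\to\pi_1W)$, and the curves in this kernel are its
\textit{meridians}. Let $\W$ be the set of all $W(\tau)$, ordered by inclusion
of kernels; we identify $\W$ with its order complex. Handlebodies are maximal
in $\W$. We need three standard facts.

\begin{enumerate}[label=(W\arabic*)]
\item\label{W1} $\dim\W\leq m$. Indeed, if $W<W'$ then $W'$ arises from $W$ by
compressing the inner boundary. This lowers the sum of $2g_i-1$ over the genera
$g_i$ of the inner boundary components, a number between $0$ and $m$ (see
\cite{BV}).
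\item\label{W2} If $W$ has meridians disjoint from a multicurve $J$, then these
normally generate the kernel of some $W(\tau)$ with $\tau$ disjoint from $J$.
To see this, take $\tau$ to be a maximal multicurve of such meridians and surger
the others along outermost arcs in its disks.
\item\label{W3} The map $\tau\mapsto W(\tau)$ is a homotopy equivalence
$\cc S\to\W$. This follows from Quillen's fiber lemma, since the preimage of
$\W_{\leq W}$ is the disk complex of $W$, which is contractible \cite{mcc}.
\end{enumerate}

\begin{definition}
A \textit{reflection} of $S$ is the isotopy class of an orientation-reversing
involution with non-empty fixed set. That fixed set is a multicurve, called the
\textit{mirror}. Let $\hW$ be obtained from $\W$ by attaching, for each
reflection $\theta$, a cone with apex $\theta$ over the fixed set $\W^\theta$.
\end{definition}

The group $\Gamma_0$ acts on $\hW$, permuting the apexes by conjugation, and
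$\dim\hW\leq m+1$.

\begin{theorem}\label{thm:acyclic}
If $L\leq\Gamma_0$ is non-trivial and reducible, then $\hW^L$ is acyclic.
\end{theorem}

\subsection{Fixed sets of reducible groups}

Fix such an $L$, and let $\sigma$ be its canonical reduction system
\cite[Ch.~7]{ivanov}. This is a non-empty multicurve fixed by $L$, and every
curve that crosses it has infinite $L$-orbit. On each component of
$S\setminus\sigma$, either $L$ is trivial or it is \textit{irreducible}, meaning
that every non-peripheral curve there has infinite orbit. Let $N\subset S$ be a
regular neighborhood of $\sigma$. We use the characteristic submanifold theorem
together with Johannson's finiteness theorem for simple manifolds
\cite{JS}, \cite[\S\S9, 10, 27]{joh}.

\begin{theorem}[Jaco--Shalen, Johannson]\label{thm:jsj}
Suppose that every meridian of $W\in\W$ crosses $\sigma$. There is a finite
family $\mathscr A$ of disjoint incompressible annuli in $W$, not
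boundary-parallel and disjoint from $N$, which is preserved up to isotopy by
all homeomorphisms of $(W,N)$, such that each piece $Q$ of $W$ cut along
$\mathscr A$ is of one of the following types.
\begin{enumerate}[label=(\roman*)]
\item An $I$-bundle over a surface of negative Euler characteristic. Its
horizontal boundary lies in $\partial W\setminus\operatorname{int}N$, and each
component of its vertical boundary comes from $\mathscr A$ or is a component of
$N$. The fibration is unique up to isotopy.
\item A Seifert piece, which meets $S$ in annuli.
\item A simple piece. Every curve in $Q\cap S$ has finite orbit under the
mapping class group of $(W,N)$.
\end{enumerate}
\end{theorem}

For $W\in\W^L$, let $\Delta(W)$ be the complex of those $J\subset\sigma$ that
are disjoint from some meridian of $W$. It is a subcomplex of the simplex
$\sigma$, and it grows with $W$. Call $W$ \textit{fibered} if it is an
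$I$-bundle with vertical boundary $N$. A fibered $W$ is a handlebody.

\begin{lemma}\label{lem:delta}
Let $W\in\W^L$. If $W$ is fibered, then $\Delta(W)=\partial\sigma$ and $L$ is
irreducible on each component of $S\setminus\sigma$. Otherwise the maximal
faces of $\Delta(W)$ have a non-empty common face.
\end{lemma}

\begin{proof}
If some meridian is disjoint from $\sigma$, then $\Delta(W)=\sigma$ and $W$ is
not fibered. Otherwise apply Theorem~\ref{thm:jsj}. Let $\sigma_W$ be the set
of $a\in\sigma$ whose annulus is a vertical side of a piece of type (i). For
such an $a$, take an essential arc in the base joining this side to itself. The
vertical disk over it is bounded by a meridian $\mu_a$, which crosses $a$ twice
and misses $\sigma\setminus a$.

\begin{claim}
Every $J\in\Delta(W)$, including $J=\varnothing$, omits some $a\in\sigma_W$.
\end{claim}

\begin{proof}[Proof of claim]
Choose an essential disk disjoint from $J$ that meets $\mathscr A$ in as few
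components as possible. There are no circles of intersection. No arc of
intersection is inessential in its annulus, since surgery along an outermost
one would keep the disk disjoint from $J$. If a spanning arc remained, one
outermost in the disk would give a boundary compression of an annulus. As the
annulus is not boundary-parallel, the result would be an essential disk
disjoint from $J$ and $\mathscr A$. So the disk lies in a piece $Q$.

Its boundary crosses some $a\in\sigma\setminus J$, and therefore has infinite
$L$-orbit. Thus $Q$ is of neither type (ii) nor type (iii). The horizontal
boundary of $Q$ misses $\sigma$, so $a\in\sigma_W$.
\end{proof}

Hence $\sigma_W\neq\varnothing$, and the maximal faces of $\Delta(W)$ are the
$\sigma\setminus a$ for $a\in\sigma_W$. They share the face
$\sigma\setminus\sigma_W$. If $W$ is fibered then $\sigma_W=\sigma$.

Suppose conversely that $\sigma_W=\sigma$. Let $Y$ be a component of
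$S\setminus\sigma$, adjacent to $a$ say. If $L$ were trivial on $Y$, a
finite-index subgroup would preserve the arc defining $\mu_a$, and hence
$\mu_a$. This is impossible as $\mu_a$ crosses $a$, so $L$ is irreducible on
$Y$. The curves of $\partial\mathscr A$ have finite orbits, so any that lie in
$S$ are parallel to $\sigma$. But on each side of each component of $N$ lies a
horizontal boundary component of negative Euler characteristic, so there are no
such curves. It follows that a single piece of type (i) is all of $W$, and $W$
is fibered.
\end{proof}

For fibered $W$, exchanging the endpoints of each fiber defines a reflection
$\theta_W$ with mirror $\sigma$. By uniqueness of the fibration, $\theta_W$
commutes with every extended mapping class that preserves $W$ and $\sigma$. In
particular it commutes with $L$.

\begin{lemma}\label{lem:unique}
If $W\in\W^L$ is fibered, then $\theta_W$ is the only reflection that commutes
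with $L$ and fixes $W$.
\end{lemma}

\begin{proof}
Let $\theta$ be such a reflection. It preserves $\sigma$, so it commutes with
$\theta_W$. Its mirror is $L$-invariant, and so lies in $\sigma$ by the
irreducibility in Lemma~\ref{lem:delta}. Realize the finite group
$\langle\theta,\theta_W\rangle$ by isometries of a hyperbolic metric
\cite{ker}. Then $\theta\theta_W$ preserves orientation and fixes a geodesic
pointwise, so it is the identity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:acyclic}]
The set $\hW^L$ is $\W^L$ with a cone attached over
$\W^{\langle L,\theta\rangle}$ for each reflection $\theta$ commuting with $L$.
We must therefore show that
\begin{equation}\label{eq:iso}
\bigoplus_\theta\tH_*(\W^{\langle L,\theta\rangle})\longrightarrow\tH_*(\W^L)
\end{equation}
is an isomorphism. Let $G$ be $L$ or some $\langle L,\theta\rangle$; it
preserves $\sigma$. For a non-empty $G$-invariant $J\subset\sigma$, put
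$U_J=\{W\in\W^G:J\in\Delta(W)\}$. With $\tau$ as in \ref{W2}, the inequalities
\[
W\geq W(\tau)\leq W(\tau\cup J)\geq W(J)
\]
relate order-preserving self-maps of $U_J$. So $U_J$ is contractible.

Consider the double complex spanned by the pairs
$(W_0<\dots<W_p,\ J_0\subset\dots\subset J_q)$, placed in degree $p+q+1$. Here
$p\geq0$, $q\geq-1$, the $W_i$ lie in $\W^G$, and the $J_i$ are non-empty
$G$-invariant faces of $\Delta(W_0)$. The $U_J$ are contractible, and so is the
poset of non-empty invariant faces of $\sigma$. Filtering by $q$ thus shows
that the total homology is $\tH_*(\W^G)$.

Now filter by $p$. By Lemma~\ref{lem:delta}, the fixed set $\Delta(W_0)^G$ is a
cone unless $W_0$ is fibered, in which case $W_0$ is maximal and $p=0$. The
subcomplex with $W_0$ fibered therefore carries all the homology, and
\[
\tH_j(\W^G)\cong\bigoplus_{W\in\W^G\text{ fibered}}
\tH_{j-1}\big((\partial\sigma)^G\big),
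\]
naturally in $G$. By Lemma~\ref{lem:unique}, each fibered $W\in\W^L$ occurs on
the left of \eqref{eq:iso} exactly once, for $\theta=\theta_W$. This reflection
acts trivially on $\partial\sigma$, so \eqref{eq:iso} is an isomorphism.
\end{proof}

\subsection{Homology over reducible groups}

Define complexes of $\F\Gamma_c$-modules by
\[
\LL_c=\tC_*(\hW;\F)\otimes D_1\otimes\dots\otimes D_c,\qquad\LL=\LL_b .
\]

\begin{proposition}\label{prop:red}
If $K\leq\Gamma$ is reducible, then $H_j(K;\LL\otimes V)=0$ for all $j>t$ and
all $\F K$-modules $V$.
\end{proposition}

\begin{proof}
We show by induction on $c$ that the same holds for $\Gamma_c$ and $\LL_c$ in
degrees $j>m+1+\min(c,1)$. We may assume $K\neq1$.

For $c=0$, let $\hW'$ be the union of the sets $\hW^\gamma$ over
$1\neq\gamma\in K$. Their finite intersections are acyclic by
Theorem~\ref{thm:acyclic}, so $\hW'$ is acyclic. Hence $\LL_0$ is
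quasi-isomorphic to $C_*(\hW,\hW';\F)$, a complex of free $\F K$-modules in
degrees at most $m+1$.

Let $c\geq1$, and let $K$ fix the curve $\alpha$. Suppose first that $\alpha$
stays essential when the last puncture is forgotten, so that the image of $K$
in $\Gamma_{c-1}$ is reducible. The kernel $K\cap\Pi_c$ has infinite index in
$\Pi_c$, which contains pseudo-Anosov elements \cite{kra}. A module induced
from it therefore has no $\Pi_c$-invariants. By Shapiro's lemma and duality for
$\Pi_c$, the group $H_q(K\cap\Pi_c;D_c\otimes V)$ vanishes for $q\geq2$ if
$c=1$, and for $q\geq1$ if $c\geq2$. The Hochschild--Serre spectral sequence
completes this case.

Otherwise $c\geq2$ and $\alpha\in A_c$, so that
$D_c\cong\Z[A_c\setminus\{\alpha\}]$ as a $K$-module. By Shapiro's lemma it
suffices to show that the stabilizer in $K$ of a second curve $\alpha'\in A_c$
maps isomorphically to a reducible subgroup of $\Gamma_{c-1}$. It injects
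because no non-trivial element of $\Pi_c$ fixes two cusps. If $\alpha$ and
$\alpha'$ fill, it is trivial. If not, it fixes an essential boundary curve of
the subsurface they fill. That curve is not in $A_c$, since distinct elements
of $A_c$ cross.
\end{proof}

By \ref{W3} and Smith theory, $\cc S^\theta\to\W^\theta$ is an $\F$-homology
equivalence for each reflection $\theta$. In particular $\cc S^\theta$ has no
$\F$-homology above degree $m$, and there is an exact triangle
\begin{equation}\label{eq:tri}
\tC_*(\cc S;\F)\otimes D\longrightarrow\LL\longrightarrow
\bigoplus_\theta\tC_{*-1}(\cc S^\theta;\F)\otimes D .
\end{equation}

\subsection{A cycle}\label{sec:cycle}

Call a reflection \textit{planar} if it presents $S$ as the double of a sphere
with $g+1$ holes. Let $P$ be a right-angled hyperbolic $(2g+2)$-gon. Map its
reflection group onto $\langle\rho,\rho'\rangle\cong(\Z/2)^2$ by sending the
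sides alternately to $\rho$ and $\rho'$. The kernel uniformizes $S$, and
$\rho,\rho'$ are planar reflections.

A geodesic multicurve invariant under both meets $P$ in disjoint common
perpendiculars of pairs of non-adjacent sides; these include the sides
themselves. Every such family arises. So $\cc S^{\langle\rho,\rho'\rangle}$ is
the complex of non-crossing diagonals of a $(2g+2)$-gon, which is a sphere of
dimension $m$. By Smith theory, $\W^{\langle\rho,\rho'\rangle}$ carries a
non-zero $m$-cycle $z$ with coefficients in $\F$. The sum of the two cones
\[
\zeta=\rho*z+\rho'*z
\]
is a non-zero cycle of top degree in $\hW$. Thus $0\neq\zeta\in
H_{m+1}(\hW;\F)$.

If $b=0$, let $C$ be the trivial group and $\eta=\zeta$. If $b>0$, choose an
essential annulus in $S$ containing all the punctures. Let $C\leq B$ be the
infinite cyclic group generated by the product of opposite twists about its
two boundary curves. Each $A_c$ contains two curves inside the annulus, so
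there is a non-zero $C$-invariant element $\nu\in D\otimes\F$. Write $\F^C$ for
the module of all functions $C\to\F$. Then $\nu\otimes1$ is a non-zero
$C$-invariant element of $D\otimes\F^C$, that is, a non-zero element of
$H_1(C;D\otimes\F^C)$. Let $\eta$ be its product with $\zeta$. As $C$ acts
trivially on $\hW$, in both cases
\begin{equation}\label{eq:eta}
0\neq\eta\in H_t(C;\LL\otimes\F^C).
\end{equation}

\section{Infinite chains over the curve graph}\label{sec:chains}

Let $X$ be the vertex set of $\cc\Sigma$, with hyperbolicity constant
$\delta_X$. Fix $o\in X$, write $|x|=d(o,x)$, and let $(x|y)$ be the Gromov
product at $o$. The group $\Gamma$ acts on $\F^\Gamma$ by
$(\gamma f)(x)=f(x\gamma)$.

\begin{definition}
Let $M\subset\F^\Gamma$ consist of the $f$ for which $(\supp f)o$ is bounded.
Let $M^+\supset M$ consist of those for which $(\supp f)o$ has no accumulation
point in $\partial X$. For $Y\subset\Gamma$, let $M_Y$ consist of the $f\in M$
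supported in $YF$ for some finite $F\subset\Gamma$.
\end{definition}

Since $C$ is reducible, $M_C=\Ind_C^\Gamma\F^C$, and we may regard $\eta$ as an
element of $H_t(\Gamma;\LL\otimes M_C)$. The aim of this section is the
following.

\begin{theorem}\label{thm:persist}
The image of $\eta$ in $H_t(\Gamma;\LL\otimes M^+)$ is non-zero.
\end{theorem}

\subsection{Bounded supports}

\begin{proposition}\label{prop:bdd}
$H_j(\Gamma;\LL\otimes M/M_Y)=0$ for all $Y\subset\Gamma$ and all $j>t$.
\end{proposition}

\begin{proof}
Let $\Omega$ be the union of the closures, in the Stone--\v Cech
compactification $\beta\Gamma$, of the supports of elements of $M$. It is open
and invariant under right multiplication, and $M$ is the module $C_c(\Omega)$
of compactly supported continuous functions $\Omega\to\F$. Likewise
$M/M_Y=C_c(\Omega_0)$ for a closed invariant $\Omega_0\subset\Omega$.

\begin{claim}
Every non-empty closed invariant $\Omega'\subset\Omega$ has a non-empty
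relatively open invariant subset $O$ such that $C_c(O)$ is induced from a
reducible subgroup.
\end{claim}

\begin{proof}[Proof of claim]
If $\Omega'$ meets $\Gamma$, take $O=\Gamma$. Otherwise fix a complete marking
$\mu$. For $\omega\in\Omega'$, let $\mathscr Z(\omega)$ be the set of connected
essential subsurfaces $Z$, annuli included, such that
\[
\lim_{x\to\omega}d_Z(\mu,x^{-1}\mu)=\infty .
\]
We have $\mathscr Z(\omega\gamma)=\gamma^{-1}\mathscr Z(\omega)$, and
$\Sigma\notin\mathscr Z(\omega)$ because $\omega\in\Omega$. By Behrstock's
inequality \cite{beh}, any two members of $\mathscr Z(\omega)$ are nested or
disjoint. So $\mathscr Z(\omega)$ has uniformly bounded cardinality.

It is also non-empty. Indeed, as $\omega$ is non-principal, there is a curve
$\alpha$ for which $x^{-1}\alpha$ is not constant along $\omega$. Let $\lambda$
be a minimal sublamination of the Hausdorff limit of these geodesics. If
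$\lambda$ is a closed leaf, their twisting about it tends to infinity.
Otherwise their projections to the subsurface filled by $\lambda$ converge to
$\lambda$, and so tend to infinity \cite{kla}.

For a non-empty finite family $\mathscr Z$, the set
$\{\omega\in\Omega':\mathscr Z\subset\mathscr Z(\omega)\}$ is closed. By Baire's
theorem one of these sets has non-empty interior $U$ in $\Omega'$. Choose such
a $\mathscr Z$ of maximal cardinality. Its stabilizer $K$ is reducible and
preserves $U$, and maximality gives $U\cap U\gamma=\varnothing$ for
$\gamma\notin K$. So $O=U\Gamma$ has $C_c(O)=\Ind_K^\Gamma C_c(U)$.
\end{proof}

Suppose that $0\neq u\in H_j(\Gamma;\LL\otimes C_c(\Omega_0))$. Homology
commutes with direct limits, so Zorn's lemma gives a minimal closed invariant
$\Omega'\subset\Omega_0$ on which $u$ restricts non-trivially. Take $O$ as in
the claim. By Proposition~\ref{prop:red}, $H_j(\Gamma;\LL\otimes C_c(O))=0$.
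Hence $u$ restricts non-trivially to $\Omega'\setminus O$, a contradiction.
\end{proof}

Taking $Y=C$ and $j=t+1$ shows that $\eta$ is non-zero in
$H_t(\Gamma;\LL\otimes M)$. To pass from $M$ to $M^+$ we need a version of
Proposition~\ref{prop:bdd} with uniform control.

\subsection{Shadows}

A \textit{finite free complex} is a complex of finite length of finitely
generated free $\F\Gamma$-modules. Its \textit{cells} are the translates
$e=\gamma e_0$ of basis elements, and $e$ is \textit{located} at
$\bar e=\gamma o$. Equivariant maps between such complexes move locations a
bounded distance. Tensoring over $\Gamma$ with $M$ gives the infinite chains
with bounded support in $X$, and tensoring with $M^+$ gives those whose support
does not accumulate at $\partial X$.

Let $E$ be the universal cover of a finite simplicial $K(\Gamma,1)$, with cells
located in the same way.

\begin{lemma}\label{lem:cone}
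There is $\kappa_0$ such that for each $x\in\Gamma o$ the augmented complex
$C_*(E;\Z)$ has a contraction $h_x$ with $h_x(e)$ located within $\kappa_0$ of
a geodesic $[x,\bar e]$, for every cell $e$.
\end{lemma}

\begin{proof}
By translation we may take $x=o$. Durham, Minsky and Sisto \cite{DMS} provide
eventually constant paths $p_\gamma:\mathbb N\to\Gamma$ from $\gamma$ to $1$
with steps of bounded length, such that paths with adjacent starting points
stay uniformly close at equal times, and each projects to a uniform
unparametrized quasigeodesic in $X$. As $E$ is uniformly contractible,
induction over skeleta gives a cellular homotopy $E\times[0,\infty)\to E$ that
starts at the identity, carries $\gamma e_0\times[i,i+1]$ uniformly close to
$p_\gamma(i)$, and on each cell is eventually constant at a base vertex. Let
$h_o(e)$ be the track of $e$, suitably oriented, and apply the Morse lemma.
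\end{proof}

\begin{definition}
For $x\in X$ and $s\geq0$, the \textit{shadow} $\Sh(x,s)$ is the set of $y\in X$
with $(x|y)\geq|x|-s$. A finite free complex has \textit{shadow dimension at
most $q$} if there is $\kappa$ such that, for all $x$, $s$ and $j>q$:
\begin{itemize}
\item[$(*)$] every finite $j$-chain whose boundary vanishes on
$\Sh(x,s+\kappa)$ agrees on $\Sh(x,s)$ with the boundary of a finite chain.
\end{itemize}
\end{definition}

The $r$-neighborhood of $\Sh(x,s)$ lies in $\Sh(x,s+r)$. So this property is
invariant under equivariant homotopy equivalence, and passes from the ends of a
short exact sequence of finite free complexes to the middle. We apply the term
to any complex quasi-isomorphic to a finite free complex with the property.

\begin{lemma}\label{lem:shadow}
$\LL$ is quasi-isomorphic to a finite free complex, and has shadow dimension at
most $t$.
\end{lemma}

\begin{proof}
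We treat the two ends of \eqref{eq:tri}.

\textit{The first term.} This is $\tC_*(\cc\Sigma;\F)$ shifted down by
$b-\epsilon$, up to quasi-isomorphism. It suffices to show that
$\tC_*(\cc\Sigma;\F)$ has shadow dimension at most $m+b=-\chi(\Sigma)$. The
trivial module has shadow dimension at most $0$: a chain $c$ of positive degree
in $E$ satisfies $c-\partial h_oc=h_o\partial c$, and moving towards $o$ does
not increase Gromov products. It remains to consider unreduced chains.

Simplex stabilizers are of type F. So there is a free cocompact
$\Gamma$-complex with an equivariant map to $\cc\Sigma$ that is a homotopy
equivalence over every subcomplex \cite[\S6.1]{geo}. Thus we need only check
that $H_j(\cc\Sigma,\cc')=0$ for $j>-\chi(\Sigma)$, where $\cc'$ is the full
subcomplex on the complement of a shadow. The poset of simplices having a
vertex in $\cc'$ deformation retracts to $\cc'$. Add the other simplices $\tau$
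in order of decreasing dimension. Each addition cones off the link of $\tau$,
which is the join of the curve complexes of the components $Z$ of
$\Sigma\setminus\tau$. By \cite{harer}, $\cc Z$ has no reduced homology above
degree $-\chi(Z)-1$. So the link has none above degree $-\chi(\Sigma)-1$, as
required.

\textit{The last term.} There are finitely many $\Gamma_0$-conjugacy classes of
reflections. The thick part $\mathcal T$ of the Teichm\"uller space of $S$ is a
contractible manifold with corners, on which the extended mapping class group
acts properly and cocompactly, and there is an equivariant homotopy equivalence
$\partial\mathcal T\to\cc S$ \cite{harer,ivanov2}. By Smith theory,
$\tC_*(\cc S^\theta;\F)$ is quasi-isomorphic to
$C_{*+1}(\mathcal T^\theta,\partial\mathcal T^\theta;\F)$. This is finite free
over the centralizer of $\theta$ in $\Gamma_0$, which is reducible. It now
suffices to apply the following statement with $c=0$ and $q=m$.

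\smallskip\noindent
\textit{Let $K\leq\Gamma_c$ be reducible, with preimage $G\leq\Gamma$. Let $P$
be a finite free $\F K$-complex with no homology above degree $q$. Then
$\Ind_G^\Gamma(P\otimes D_{c+1}\otimes\dots\otimes D_b)$ has shadow dimension at
most $q$ if $c\geq1$, and at most $q+\epsilon$ if $c=0$.}
\smallskip

For $c=b$, the complex is a direct sum of copies of $P$, each located in a set
of uniformly bounded diameter, and $(*)$ can be checked one copy at a time. For
$c<b$, let $T$ be the tree of Lemma~\ref{lem:tree} for $K$. Then $D_{c+1}$ is
quasi-isomorphic to
\[
\Z[T^{(1)}]\to\Z[T^{(0)}]\quad\text{or}\quad
\Z[A_{c+1}]\oplus\Z[T^{(1)}]\to\Z[T^{(0)}],
\]
where $T^{(0)}$ and $T^{(1)}$ are the sets of vertices and edges. The first
complex applies when $c=0$ and lies in degrees $1,0$. The second applies when
$c\geq1$ and lies in degrees $0,-1$. Each stabilizer is reducible, and by
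Lemma~\ref{lem:tree} $P$ is quasi-isomorphic to a finite free complex over it.
The statement follows by downward induction on $c$.
\end{proof}

For the rest of this section we replace $\LL$ by a finite free model. Let
$c_0$ bound the distance that $\partial$ moves locations, let $\delta$ be the
transpose of $\partial$, and let $X_R=\{x\in X:|x|\leq R\}$.

\begin{lemma}\label{lem:local}
There is $\kappa$ with the following property. For all $x$, $s$, $R$ and $j>t$
there is $R'$ such that, if $u$ is a finite $j$-cochain supported in $\Sh(x,s)$
and $\delta u$ vanishes on $X_{R'}$, then $u=\delta w$ on $X_R$ for some finite
cochain $w$ supported in $\Sh(x,s+\kappa)$.
\end{lemma}

\begin{proof}
We first show that for large $\kappa$, $(*)$ holds with ``boundedly supported''
in place of ``finite''. Let $Y=\{\gamma:\gamma o\notin\Sh(x,s+\kappa)\}$.

For each $f\in\Gamma$, only finitely many $\gamma\in Y$ have
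$\gamma fo\in\Sh(x,s+\kappa/2)$. Indeed, for such $\gamma$ the geodesic
$\gamma[o,fo]$ passes within a distance depending only on $\delta_X$ of the
points of $[o,x]$ at distances $s+\kappa$ and $s+\kappa/2$ from $x$. So
$\gamma^{-1}$ carries these two points close to two of the finitely many
vertices of $[o,fo]$. The action on $X$ is acylindrical \cite{bow}. Hence, once
$\kappa$ exceeds a constant depending only on $\Sigma$, this leaves finitely
many possibilities for $\gamma$.

Let $c$ be a boundedly supported $j$-chain with $\partial c=0$ on
$\Sh(x,s+\kappa)$. By Proposition~\ref{prop:bdd} there is a boundedly supported
$c'$ such that $c-\partial c'$ has coefficients in $M_Y$. By the previous
paragraph, the restriction of $c-\partial c'$ to $\Sh(x,s+\kappa/2)$ is finite.
The boundary of this restriction vanishes on $\Sh(x,s+\kappa/2-c_0)$, and
Lemma~\ref{lem:shadow} gives the desired form of $(*)$.

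We now dualize. Let $V$ be the space of $j$-chains $c$ supported in $X_R$ with
$\partial c=0$ on $\Sh(x,s+\kappa)$. It is a compact group in the product
topology. Let $V_{R'}$ consist of the $c\in V$ that agree on $\Sh(x,s)$ with
the boundary of a chain supported in $X_{R'}$. These are closed subgroups, and
they exhaust $V$. By Baire's theorem one of them has finite index, so
$V=V_{R'}$ for some $R'$.

A cochain $u$ as in the statement annihilates $V_{R'}=V$. But $V$ is the
annihilator of the span of the $\delta w$ and of the finite cochains vanishing
on $X_R$. So $u$ lies in that span.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:persist}]
It remains to show that $H_t(\Gamma;\LL\otimes M)\to H_t(\Gamma;\LL\otimes
M^+)$ is injective. We begin by pushing cochains towards $\partial X$.

\begin{claim}
There are a constant $s$ and a linear map $h$ of degree $-1$, defined on finite
cochains of degree greater than $t$, with the following properties. Put
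$\Phi=1+\delta h+h\delta$. For each $(t+1)$-cell $e$, the cochains $he$ and
$\Phi e$ are finite and supported in $\Sh(\bar e,s)$, and $\Phi e$ vanishes on
$X_{|\bar e|+\delta_X+1}$.
\end{claim}

\begin{proof}[Proof of claim]
Put $s_j=0$ above the top degree of $\LL$, and $s_j=s_{j+1}+3c_0+\kappa$
otherwise. Put $R(e)=|\bar e|+\delta_X+1$ on $(t+1)$-cells. Suppose $R$ is
defined on $j$-cells. For a $(j+1)$-cell $e'$, let $R(e')$ be the largest of
the numbers $R'$ given by Lemma~\ref{lem:local} for
$(\bar e,\,s_{j+1}+2c_0,\,R(e))$, as $e$ ranges over $\supp\partial e'$.

We construct $h$ by downward induction so that, for each $j$-cell $e$, both
$he$ and $\Phi e$ are supported in $\Sh(\bar e,s_j)$ and $\Phi e$ vanishes on
$X_{R(e)}$. The cochain $u=e+h\delta e$ is supported in
$\Sh(\bar e,s_{j+1}+2c_0)$, and $\delta u=\Phi\delta e$. So
Lemma~\ref{lem:local} applies to $u$, and we set $he=w$. Finally take
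$s=s_{t+1}$.
\end{proof}

Say that $e'$ \textit{follows} $e$ if $e'\in\supp\Phi e$. If each term of a
sequence $e_0,e_1,\dots$ of $(t+1)$-cells follows the previous one, then
$|\bar e_{i+1}|>|\bar e_i|+\delta_X+1$. Hyperbolicity and downward induction on
$i$ then give $(\bar e_i|\bar e_k)\geq|\bar e_i|-s-\delta_X$ for all $k\geq i$.
In particular, an infinite sequence of this kind converges to a point of
$\partial X$.

Let $v$ be a $(t+1)$-chain with coefficients in $M^+$ such that $\partial v$
has bounded support. Let $\Psi=1+h^*\partial+\partial h^*$ be the transpose of
$\Phi$. Then $\Psi^nv\to0$ pointwise. Otherwise there would be arbitrarily long
sequences as above from a fixed cell to $\supp v$. By K\"onig's lemma and the
estimate just given, $\supp v$ would accumulate at $\partial X$.

The chain $v_0=h^*\partial v$ has bounded support, because $\Sh(\bar e,s)$
misses any given ball when $|\bar e|$ is large. Since $\Psi$ reduces the radius
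of a bounded support by at least $1$, the sum $v'=\sum_i\Psi^iv_0$ is finite
and has bounded support. Now
\[
v=\Psi^nv+\sum_{i<n}\Psi^i(v_0+\partial h^*v),
\]
and $\Psi$ takes cycles to cycles. Applying $\partial$ and letting $n\to\infty$
gives $\partial v=\partial v'$.
\end{proof}

\section{Dimension of the boundary}\label{sec:dim}

\subsection{Planar reflections}

Let $\theta$ be a planar reflection, so that $S$ is the double of a sphere $F$
with $g+1$ holes. Doubling embeds $\PMod(F)$ as a reducible subgroup
$H_\theta\leq\Gamma_0$; it acts trivially on homology since each curve in $F$
is homologous to its mirror image. It is a duality group of type F and of
dimension $g-2>0$. Let $D_\theta$ be its dualizing module.

For a finite set $J$ of curves, the intersection $\cc_J$ of their closed stars
in $\cc S$ is empty if $J$ fills. Otherwise it is a cone on the boundary
multicurve of the subsurface filled by $J$.

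\begin{lemma}\label{lem:planar}
There is an $H_\theta$-invariant subcomplex $\cc_\theta\subset\cc S$ containing
$\cc S^\theta$, whose reduced integral homology is $D_\theta$, concentrated in
degree $m$. The inclusion $\cc S^\theta\subset\cc_\theta$ is an $\F$-homology
equivalence.
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the union of the closed stars of the curves disjoint from
the mirror. All finite intersections of these stars are contractible, so
$\mathcal N$ is contractible. Embed the arc complex $A$ of $F$ in $\cc S$ by
doubling, and put $\cc_\theta=A\cup\mathcal N$. An invariant multicurve either
consists of doubled arcs or has a component disjoint from the mirror. So
$\cc S^\theta=A\cup\mathcal N^\theta$, and the last assertion follows from
Smith theory.

The simplices of $A$ outside $\mathcal N$ are the arc systems that cut $F$ into
disks. Their interiors triangulate the product of the Teichm\"uller space of
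the $(g+1)$-punctured sphere with an open $g$-simplex \cite[\S1]{harer}. This
is a contractible manifold of dimension $3g-4$, on which $H_\theta$ acts freely
and preserving orientation, with finitely many orbits of simplices. By Poincar\'e
duality,
$\tH_j(\cc_\theta)=H_j(A,A\cap\mathcal N)\cong H^{3g-4-j}(H_\theta;\Z
H_\theta)$.
\end{proof}

The next lemma adapts Broaddus's proof that $\St$ is cyclic \cite{broad}.

\begin{lemma}\label{lem:gen}
The images of the groups $\tH_m(\cc_\theta)$, for $\theta$ planar, generate
$\St$.
\end{lemma}

\begin{proof}
The complex $\cc S$ is equivalent to the nerve of its cover by closed stars,
whose simplices are the non-filling sets of curves. If no proper subfamily of
$c_1,\dots,c_{2g}$ fills, the boundary of this simplex defines a class
$\langle c_1,\dots,c_{2g}\rangle\in\St$. It is represented by any map carried
by the $\cc_J$, and it vanishes if the whole family does not fill.

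The classes of systems of $2g$ essential loops, disjoint except at a common
base point, generate $\St$. Indeed, the arc complex of $\Sigma_g^1$ is
contractible, and fewer than $2g$ loops never fill. So the $m$-th homology of
the subcomplex of non-filling arc systems is generated by boundaries of
$(2g-1)$-simplices. Harer's equivalence from this subcomplex to $\cc S$ takes
boundaries of regular neighborhoods, and so is carried by the $\cc_J$
\cite[\S3]{harer}.

Two loops are \textit{linked} if their ends alternate at the base point. A
\textit{tail} in a system is a sequence $c_1,\dots,c_l$ in which each $c_i$
with $i<l$ is linked with its neighbors in the sequence and with no other loop.
Any single loop is a tail. Suppose that a system with non-zero class has a tail
of length $l<2g$. Its complement is a disk, so we can add a loop $c_0$ joining
the two corners adjacent to one end of $c_1$. This loop is linked only with
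$c_1$. The resulting $2g+1$ loops express our class as a signed sum of the
classes in which $c_0$ replaces one of the old loops. If that loop is $c_j$
with $j\leq l$, then $c_0,\dots,c_{j-1}$ can be made disjoint from the
remaining curves, and the class is zero. The other terms have longer tails.

So $\St$ is generated by the classes of chains of $2g$ curves. By change of
coordinates, such a chain is given by $2g$ consecutive sides of the polygon in
Section~\ref{sec:cycle}. Each $\cc_J^\rho$ is then a cone, so the class is
carried by $\cc S^\rho\subset\cc_\rho$.
\end{proof}

Call a $\Gamma$-module $V$ \textit{flabby} if $H^q(K;V)=0$ for all $q>0$ and
all reducible $K\leq\Gamma$ of type F. This holds if $V$ is a directed union of
coinduced $K$-modules for each such $K$. For instance $M^+$ is flabby: replacing
a support $Y$ by $YK$ changes $Yo$ by a bounded amount, and $\F^{YK}$ is
coinduced.

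\begin{proposition}\label{prop:flabby}
Let $V$ be flabby.
\begin{enumerate}[label=(\roman*)]
\item If $\theta$ is planar and $G_\theta\leq\Gamma$ is the preimage of
$H_\theta$, then $H_i(G_\theta;D_\theta\otimes D\otimes V)=0$ for
$i\leq\epsilon$.
\item $H^j(\Gamma;V)=0$ for $j>4g+b-6$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $K\leq\Gamma_c$ is reducible and of type F, then its preimage $G\leq\Gamma$
has $H^q(G;V)=0$ for $q>b-c$. This follows by downward induction on $c$, using
the Mayer--Vietoris sequence for the tree of Lemma~\ref{lem:tree}.

The group $G_\theta$ has dimension $g-2+b+\epsilon$ and dualizing module
$D_\theta\otimes D$. So the group in (i) is $H^q(G_\theta;V)$ for some
$q\geq g-2+b>b$, and it vanishes.

By Lemma~\ref{lem:gen} there is an exact sequence of $\Gamma_0$-modules
\[
0\to Q\to\bigoplus_{\theta\text{ planar}}\Ind_{H_\theta}^{\Gamma_0}D_\theta
\to\St\to0 .
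\]
With (i) this gives $H_0(\Gamma;\St\otimes D\otimes V)=0$. If $b>0$, then
$H_0(B;D\otimes V)=H^{b+1}(B;V)=0$. Hence $H_0(\Gamma;Q\otimes D\otimes V)=0$,
and so $H_1(\Gamma;\St\otimes D\otimes V)=0$ as well. Now apply
\eqref{eq:dual}.
\end{proof}

\begin{proposition}\label{prop:nonzero}
$H^{4g+b-6}(\Gamma;M^+)\neq0$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:persist}, $\eta$ is non-zero in
$H_t(\Gamma;\LL\otimes M^+)$. Its image in the homology of the last term of
\eqref{eq:tri} is a sum of two classes, one for each of $\theta=\rho,\rho'$.
Since $C\leq B\leq G_\theta$, Lemma~\ref{lem:planar} shows that each comes from
$H_\epsilon(G_\theta;D_\theta\otimes D\otimes M^+)$. This group is zero by
Proposition~\ref{prop:flabby}. So $\eta$ lifts to a non-zero element of
$H_{1+\epsilon}(\Gamma;\St\otimes D\otimes M^+)$, and \eqref{eq:dual} applies.
\end{proof}

\subsection{Cohomology of the boundary}

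The space $\overline X=X\cup\partial X$ is metrizable. Fix coefficients $\Z$ or
$\F$. Assigning to an open set the functions on the $j$-cells of $E$ located in
it defines a flasque sheaf on $\overline X$. For closed $Z\subset\partial X$,
the restriction of this sheaf to $Z$ is flasque, and its global sections are
the $j$-cochains on $E$ modulo those that vanish near $Z$
\cite[II.3.3]{god}.

The coboundary moves locations a bounded distance, so it makes these
restrictions into a complex of sheaves. By Lemma~\ref{lem:cone}, applied with
$x$ near a given point of $Z$, this complex resolves the constant sheaf. Thus
\textit{$\check H^*(Z)$ is computed by germs along $Z$ of cochains on $E$.}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
Put $r=4g+b-6$. The $\F$-cochains vanishing near $\partial X$ compute
$H^*(\Gamma;M^+)$, and $E$ is contractible. Hence
\[
\check H^{r-1}(\partial X;\F)\cong H^r(\Gamma;M^+)\neq0,
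\]
and $\dim\partial X\geq r-1$.

For the upper bound we use integer coefficients. Since $\partial X$ is
metrizable and finite-dimensional \cite{gabai}, the theorems of Hopf and
Alexandroff \cite{dowker} reduce us to showing that
$\check H^{j-1}(\partial X)\to\check H^{j-1}(Z)$ is onto for all $j\geq r$ and
all closed $Z\subset\partial X$.

\begin{claim}
There is $c$ such that each $(j+1)$-cocycle on $E$ is the coboundary of a
cochain located within distance $c$ in $X$ of its support.
\end{claim}

\begin{proof}[Proof of claim]
Let $I$ be the set of all $(j+1)$-cocycles. Let $V$ consist of the functions
$f:I\times\Gamma\to\Z$ such that $d(\gamma o,\supp w)$ is bounded as
$(w,\gamma)$ ranges over $\supp f$. This module is flabby for the same reason
as $M^+$. The family of all $w\in I$ is a single cocycle with coefficients in
$V$, and it is a coboundary by Proposition~\ref{prop:flabby}.
\end{proof}

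Represent a class in $\check H^{j-1}(Z)$ by a cochain $u$ such that
$w=\delta u$ vanishes near $Z$. Let
\[
\Lambda_R=\{x\in X:(x|z)\geq|x|-R\text{ for some }z\in Z\},
\]
and let $w_0$ be the restriction of $w$ to $\Lambda_R$. The set $\Lambda_R$
accumulates only at $Z$, so $w_0$ vanishes near $\partial X$. The cocycle
$\delta w_0=\delta(w_0-w)$ is supported uniformly close both to $\supp w_0$ and
to $X\setminus\Lambda_R$. Write $\delta w_0=\delta w_1$ as in the claim. For
large $R$, the cocycle $w'=w-w_0+w_1$ vanishes on $\Lambda_{R/2}$ and agrees
with $w$ near $\partial X$.

The cochain $v=w'\circ h_o$ satisfies $\delta v=w'$, and we assert that it
vanishes near $Z$. If not, there are $y_i\to z\in Z$ and points $x_i$ in the
support of $w'$ within $\kappa_0$ of $[o,y_i]$. If $|x_i|\to\infty$ then
$x_i\to z$, whereas $w'$ vanishes near $Z$. If the $x_i$ have a bounded
subsequence, then some $x_i$ lies in $\Lambda_{R/2}$, provided $R$ is large
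compared with $\kappa_0$ and $\delta_X$. This is also impossible. So $u-v$
agrees with $u$ near $Z$ and is a cocycle near $\partial X$.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Theorem~\ref{thm:nob}]
Let $n=\xi-1$. The space $\R^p_q$ has dimension $q$, and it is
$(q-1)$-connected by general position. Since $4g+b-7>n$ for $g\geq4$, it
suffices to show that $\partial X$ is not $n$-connected.

Glue $\Sigma$ from hyperbolic pairs of pants so that the seams match. Reflection
in the seams is an isometric involution $\theta$ that preserves each pants
curve. It fixes no ending lamination. Indeed, a leaf of an invariant ending
lamination would cross the mirror at least twice, each time perpendicularly,
and so would be closed.

The fixed set of $\theta$ in $\mathcal{PML}\cong S^{2n+1}$ contains an
$n$-simplex, so by Smith theory it is an $\F$-homology sphere of dimension at
least $n$. By Alexander duality its complement has no $\F$-cohomology above
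degree $n$. The characteristic class $w$ of the free involution on the
complement therefore satisfies $w^{n+1}=0$. The same then holds on the subset
$\mathcal{FPML}$ of filling laminations.

The map $\mathcal{FPML}\to\partial X$ is closed, with compact convex fibers
\cite[\S1]{gabai}. So $w^{n+1}=0$ on $\partial X/\theta$ by the
Vietoris--Begle theorem. If $\partial X$ were $n$-connected, it would receive
an equivariant map from the antipodal $S^{n+1}$, where $w^{n+1}\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asdim}]
Suppose $\asdim\A\leq q$. Take a uniformly bounded cover of $\A$ with large
Lebesgue number whose nerve $\mathcal N$ has dimension at most $q$. An orbit
map $\Gamma\to\A$ then gives a simplicial map $f:E\to\mathcal N$. The
projection $\A\to X$ is coarsely Lipschitz and coarsely equivariant. So we can
locate the simplices of $\mathcal N$ in $X$ in such a way that $f$ and
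$\partial$ move locations a bounded distance.

Using the contractions of Lemma~\ref{lem:cone} and induction on degree, we
obtain a chain map $f':C_*(\mathcal N)\to C_*(E)$ and a chain homotopy from
$f'f$ to the identity, both moving locations a bounded distance. The transpose
of the homotopy preserves the cochains that vanish near $\partial X$, and
$f'f=0$ above degree $q$. Hence $H^j(\Gamma;M^+)=0$ for $j>q$, and
Proposition~\ref{prop:nonzero} gives $q\geq4g+b-6$.
\end{proof}

\end{document}
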